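\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\newcommand{\les}{\lesssim}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\begin{abstract}
We study the ground states $Q_\omega$ of the pure power equation
\[ i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,\quad d=2,3. \]
For every irrational $p$ in an interval $(p_0,1+\frac4d)$ we prove that they are asymptotically stable under radial perturbations in $H^1$:
\[ \|\nabla(u(t)-e^{i\theta(t)}Q_{\omega_+}-e^{it\Delta}u_+)\|_{2}\to0,\qquad t\to\infty. \]
No spectral hypothesis and no Fermi golden rule is assumed. We show that a persistent oscillation creates zeros of $u$ in the tail of the soliton, and that the limited smoothness of $|u|^{p-1}u$ makes these zeros radiate.
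\end{abstract}

\title[Asymptotic Stability of Pure Power Ground States]{Asymptotic stability of ground states of the pure power Schr\"odinger equation in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Free Schr\"odinger waves disperse. The focusing equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+F(u)=0,\qquad F(z)=|z|^{p-1}z,\qquad x\in\R^d,
\end{equation}
has in addition the standing waves $e^{i\omega t}Q_\omega$. Here $Q_\omega(x)=\omega^{1/(p-1)}Q(\sqrt\omega x)$, and $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^p$. For $1<p<p_*:=1+\frac4d$, Cazenave and Lions \cite{CL} proved in 1982 that these waves are orbitally stable; see also \cite{W}. The problem of asymptotic stability is whether a nearby solution settles down to one of them. To our knowledge this has not been decided for any $p<p_*$ when $d\ge2$.

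The usual approach starts from the linearized operator
\[
\cH=\cH_0+V=\left[\begin{array}{cc}-\Delta+1&0\\0&\Delta-1\end{array}\right]
+\left[\begin{array}{cc}-V_1&-V_2\\V_2&V_1\end{array}\right],
\]
where $V_1=\frac{p+1}2Q^{p-1}$ and $V_2=\frac{p-1}2Q^{p-1}$. Dispersive estimates for $e^{it\cH}$ were obtained in \cite{ES} for $d=3$, and by Erdo\u gan and Green \cite{EG} for $d=2$, following the scalar result \cite{Sc}. These papers assume that there are no embedded eigenvalues. That assumption was recently verified by Kim \cite{Kim}; see \cite{CGP} for $d=1$.

Three difficulties separate the linear theory from \eqref{NLS}. First, $\cH$ has eigenvalues $\pm\lambda$ in the gap $(-1,1)$, with $\lambda\to0$ as $p\uparrow p_*$, see \cite{CGNT}. The corresponding oscillations are expected to be damped through a resonance of order about $1/\lambda$. The nonvanishing of its coefficient, the Fermi golden rule, is a hypothesis in the general theory \cite{Si,BP,SW,CT,Cu,CM1}. Second, that theory uses normal forms of the same order, while $F$ is not even $C^3$. Third, for $p<p_*$ there are solitons of arbitrarily small $H^1$ norm, so small data need not scatter. In dimension one, see \cite{CP} for the integrable power $p=3$, \cite{CM2} for nearby powers under a Fermi golden rule hypothesis, and \cite{Ma} for small solitons of the cubic-quintic equation.

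We prove the following.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$. There is $p_0\in(2,p_*)$ such that for every irrational $p\in(p_0,p_*)$ the following holds with some $\delta>0$. If $u$ is a radial solution of \eqref{NLS} with $\|u(0)-Q\|_{H^1}<\delta$, then there are $\omega_+>0$, $u_+\in H^1$ and a real function $\theta$ such that
\[
\lim_{t\to\infty}\|\nabla(u(t)-e^{i\theta(t)}Q_{\omega_+}-e^{it\Delta}u_+)\|_2=0 .
\]
In particular $e^{-i\theta(t)}u(t)\to Q_{\omega_+}$ in $L^q$ for $2<q<\frac{2d}{d-2}$.
\end{theorem}

A solution $u\in C\cap L^\infty(\R;H^1)$ is called \emph{nonradiative} if $e^{-it\Delta}u(t)\rightharpoonup0$ both as $t\to\infty$ and as $t\to-\infty$. Theorem~\ref{thm:main} is a consequence of a rigidity statement.

\begin{theorem}\label{thm:rigid}
For $d$ and $p$ as above there is $\delta>0$ such that every radial nonradiative solution with $\sup_t\inf_\theta\|u(t)-e^{i\theta}Q\|_{H^1}<\delta$ is a standing wave $e^{i(\omega t+\theta)}Q_\omega$.
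\end{theorem}

We do not treat nonradial data, rational powers, or powers far from $p_*$. We obtain no rate, and we do not claim that the remainder tends to zero in $L^2$. The number $p_0$ is fixed by finitely many inequalities between exponents. Irrationality is used only in Section~\ref{sec:rigid}.

The idea of the proof is as follows. A persistent perturbation of $e^{it}Q$ has a tail which decays more slowly than $Q$ and rotates at a lower frequency. At some large radius the two tails have a common size $\eta$, and there $u$ must vanish from time to time. Since $F$ is not smooth at the origin, these zeros emit waves of high frequency. Their amplitude is $\eta^p$ up to powers of $\log\frac1\eta$, and we show that nothing else can cancel them. This replaces the Fermi golden rule.

The reduction of asymptotic stability to a rigidity theorem is due to Martel and Merle \cite{MM}; see also \cite{KK}. The two Duhamel formulas for nonradiative solutions come from Tao \cite{T1,T2}. We combine them with the incoming and outgoing decompositions of \cite{En,KTV,KVZ}. Lemma~\ref{lem:fast} adapts Kim's argument \cite{Kim} to eigenvalues in the gap. Obstructions to breathers which arise from complex singularities are known for wave equations \cite{SK,BMW}. The singularities used here are real.

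From now on $d\in\{2,3\}$ and $2<p<p_*$. Radial functions are written as functions of $r=|x|$.

\section{Spectral Theory of the Linearized Operator}\label{sec:spec}

Let $L_-=-\Delta+1-Q^{p-1}$, $L_+=-\Delta+1-pQ^{p-1}$ and $\dot Q=\frac2{p-1}Q+rQ'$. Then $L_-Q=0$, $L_+\dot Q=-2Q$, and $Q\approx\la r\ra^{-(d-1)/2}e^{-r}$. We use three facts about radial functions from \cite{W,Kw}. The operator $L_+$ has no kernel. One has $\la L_+f,f\ra>0$ for nonzero $f\in H^1$ orthogonal to $Q$. The generalized kernel of $\cH$ is spanned by $(Q,-Q)$ and $(\dot Q,\dot Q)$.

Let $h_\pm(z)=J_0(z)\pm iY_0(z)$ if $d=2$, and $h_\pm(z)=\pm e^{\pm iz}/(iz)$ if $d=3$. Put $j=\frac12(h_++h_-)$. For $z\gtrsim1$, $e^{\mp iz}h_\pm(z)$ is a classical symbol of order $-\frac{d-1}2$. On radial functions, $R_0^\pm(\sigma)=(-\Delta-\sigma\mp i0)^{-1}$ has the kernel
\begin{equation}\label{green}
R_0^\pm(k^2)(r,r')=\pm ic_dk^{d-2}\,j(k\min(r,r'))\,h_\pm(k\max(r,r'))
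\end{equation}
with respect to $r'^{d-1}dr'$, where $c_d>0$. Negative $\sigma$ is reached by analytic continuation. Let $\cR_0^+(\lambda)=(\cH_0-\lambda-i0)^{-1}$ and $M(\lambda)=I+V\cR_0^+(\lambda)$. The latter acts on pairs of radial functions in $e^{-r/2}L^2$.

\begin{lemma}\label{lem:res}
There is a finite set $\Sigma=-\Sigma\subset\R$ such that
\[ \|\partial_\lambda^lM(\lambda)^{-1}\|\les_l1+\operatorname{dist}(\lambda,\Sigma)^{-C_l},\qquad\lambda\in\R\setminus\Sigma,\quad l\ge0. \]
It contains $0$, $\pm1$ and the radial eigenvalues of $\cH$ in $(-1,1)$. Moreover $M(1+k^2)^{-1}$ is bounded and analytic for $\Re k$ large and $|\Im k|<\frac14$.
\end{lemma}

\begin{proof}
We have $|V|\les e^{-r}$. By \eqref{green}, $V\cR_0^+$ is compact and continues analytically from the upper half plane across $\R\setminus\{\pm1\}$. Its norm at $\pm(1+k^2)$ is $O(1/|k|)$ in the stated region. By the analytic Fredholm theorem it remains to consider the thresholds, say $\lambda=1+k^2$ with $k$ small.

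There $M=I+K(k)+B(k)\log k$. The operator $K$ is compact and analytic, and $B$ is a tensor product of two analytic vectors ($B=0$ if $d=3$). Write $K$ as a fixed finite rank operator plus one of norm less than $\frac12$. This reduces the inversion of $M$ to that of a matrix whose entries are polynomials in $\log k$ with analytic coefficients. Its determinant is not identically zero. Hence it is $\gtrsim|k|^C$ for small $k$ in the closed first quadrant, and Cramer's rule applies.
\end{proof}

Fix $\gamma\in(0,\frac1{10})$ so that $1-(1-\gamma)^2$ is smaller than every positive element of $\Sigma$ and does not belong to the additive group generated by $\Sigma$.

\begin{lemma}\label{lem:fast}
If $\lambda\in\R\setminus\{0\}$ and $f$ is a radial solution of $\cH f=\lambda f$ with $|f|\les Q^{1-\gamma}$, then $f=0$.
\end{lemma}

\begin{proof}
We may take $\lambda>0$ and $f=(f_1,f_2)$ real and nonzero. At infinity the system is an exponentially small perturbation of two decoupled Bessel equations, so it has a basis of solutions with the corresponding asymptotics. By the choice of $\gamma$, after normalization,
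\[ f_2\sim r^{-(d-1)/2}e^{-\sqrt{1+\lambda}\,r},\qquad f_1=o(f_2). \]
Put $a=f_1+f_2$ and $\beta=(f_1-f_2)/Q$. Then $L_+a=\lambda\beta Q$ and $L_-(\beta Q)=\lambda a$. Write $w=r^{d-1}$ and $m_\phi(r)=\int_0^r\phi Qw$. The second equation gives $wQ^2\beta'=-\lambda m_a$ and $m_a(\infty)=0$. Thus $\beta'>0$ for large $r$.

Let $\psi\ne0$ be a solution of $L_+\psi=0$ that is regular at the origin. It grows exponentially. We have
\[ m_{\dot Q}=\Big(\frac2{p-1}-\frac d2\Big)m_Q+\frac12r^dQ^2>0. \]
The function $g=m_\psi\dot Q-m_{\dot Q}\psi$ has no zero $\rho>0$. Otherwise $m_\psi(\rho)\dot Q-m_{\dot Q}(\rho)\psi$, truncated to $r<\rho$, would be a nonzero $H^1$ function orthogonal to $Q$ on which the form of $L_+$ vanishes. Choose the sign of $\psi$ so that $g>0$. Then $(m_\psi/m_{\dot Q})'=-Qwg/m_{\dot Q}^2<0$.

For $\phi\in\{\dot Q,\psi\}$ write $L_+\phi=\kappa Q$, and set
\[ B_\phi=w(a\phi'-a'\phi)-\lambda\beta m_\phi+\kappa m_a. \]
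Then $B_\phi'=-\lambda\beta'm_\phi$, and $B_\phi$ vanishes at $0$ and at $\infty$. Taking $\phi=\dot Q$ shows that $\beta'$, and hence $m_a$, has a largest zero $\rho>0$. Let $A=am_{\dot Q}-\dot Qm_a$. Since $w(\dot Q\psi'-\dot Q'\psi)=-2m_\psi$, we find for $r>\rho$ that
\begin{align*}
\frac{w(Ag'-A'g)}{m_{\dot Q}}&=m_\psi B_{\dot Q}-m_{\dot Q}B_\psi\\
&=\lambda\int_r^\infty\beta'(r')\big[m_\psi(r)m_{\dot Q}(r')-m_{\dot Q}(r)m_\psi(r')\big]dr'>0.
\end{align*}
So $A/g$ decreases to zero on $(\rho,\infty)$, and $A>0$ there. Therefore $(m_a/m_{\dot Q})'=QwA/m_{\dot Q}^2>0$. This contradicts $m_a(\rho)=m_a(\infty)=0$.
\end{proof}

\section{Properties of Nonradiative Solutions}\label{sec:nonrad}

In this section solutions are radial and bounded in $H^1$, and the constants depend on the solution only through that bound. We write $F=F(u)$, and $P_N$ for the Littlewood--Paley projections in $x$. See \cite{Caz} for the local theory.

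The functions $F(t)$ and $\nabla F(t)$ are bounded in $L^1\cap L^{4/3}$. By the radial inequality
\begin{equation}\label{strauss}
|f(r)|^2\les r^{1-d}\|f\|_2\|\nabla f\|_2,
\end{equation}
their $L^1$ norms on $|x|>\rho\ge1$ are $O(\rho^{-(p-2)/2})$. If $\widehat\psi\in C_c^\infty(\R^d\setminus0)$, then $e^{i\tau\Delta}\psi$ is $O(\la\tau\ra^{-1})$, and it decays rapidly on $|x|\le c|\tau|$. Thus
\begin{equation}\label{cook}
|\la F(t),e^{i\tau\Delta}\psi\ra|\les_\psi\la\tau\ra^{-p/2},
\end{equation}
which is integrable in $\tau$. In particular a nonradiative solution satisfies, weakly and with either sign,
\begin{equation}\label{duh}
u(t)=-i\int_0^{\pm\infty}e^{-i\tau\Delta}F(t+\tau)\,d\tau .
\end{equation}

\begin{lemma}\label{lem:limit}
Let $u$ be a solution on $[0,\infty)$. Then $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H^1$. Every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+t)$ converges weakly, for all $t$, to a nonradiative solution.
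\end{lemma}

\begin{proof}
The first claim follows from \eqref{cook}. Local compactness, and uniqueness in $L^\infty H^1$, give a limiting solution $u_\infty$. By \eqref{cook}, for $T>0$,
\[ \la u(t_n+T),e^{iT\Delta}\psi\ra=\la e^{it_n\Delta}u_+,\psi\ra+O(T^{1-p/2}). \]
The same holds with $-T$ on the left and $u(0)$ in place of $u_+$. Let $n\to\infty$ and then $T\to\infty$.
\end{proof}

For the rest of the section $u$ is nonradiative, and $a(r)=\sup_t|u(t,r)|$. Here and in Section~\ref{sec:far}, $\eps$ denotes various positive numbers which depend only on $p$ and tend to zero as $p\uparrow p_*$.

\begin{lemma}\label{lem:decay}
The function $u$ is bounded. It is uniformly H\"older continuous, of order $\frac14$ in $x$ and $\frac1{14}$ in $t$. Moreover $a(r)\les\la r\ra^{-\alpha}$ with $\alpha=\frac d2-\eps$.
\end{lemma}

\begin{proof}
For $r\ge1$ the spatial regularity follows from radial symmetry. For $r\le2$ apply $P_{>1}$ to \eqref{duh}. The part $|\tau|\le1$ is bounded in $W^{1,4}$ by the $L^{4/3}\to L^4$ dispersive estimate. The rest is bounded in $W^{1,\infty}(r\le2)$, as in \eqref{cook}. Regularity in time follows by interpolation with $\|u(t)-u(t')\|_2\les|t-t'|^{1/2}$.

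For $Nr\ge1$, split $j(kr)=\frac12(h_++h_-)(kr)$ in the radial kernel of $P_Ne^{-i\tau\Delta}$, as in \cite{KTV,KVZ}. This gives
\[ K^\pm=c\int h_\pm(kr)j(kr')e^{i\tau k^2}\varphi(k/N)k^{d-1}dk, \]
with $\varphi\in C_c^\infty(0,\infty)$. Let $\pm\tau>0$. Van der Corput's lemma gives $|K^\pm|\les(rr')^{-(d-1)/2}|\tau|^{-1/2}$. If $r'\le c(r+N|\tau|)$, integration by parts gives $|K^\pm|\les_l N^d(Nr+N^2|\tau|)^{-l}$. For each piece we use \eqref{duh} with the matching sign.

Suppose that $a(r)\les\la r\ra^{-\alpha}$ for some $0<\alpha\le\frac d2$. Then $\|F\|_{L^1(|x|>\rho)}\les\rho^{-\alpha(p-2)}$. Use \eqref{strauss} for frequencies below $N$ and the kernel bounds above $N$. If $N\ge r^{-1+c}$ and $r\ge1$, we get
\[ a(r)\les r^{-(d-1)/2}\big(N^{1/2}+N^{-1/2}r^{1-d/2-\alpha(p-2)}\big). \]
The choice $N=r^{1-d/2-\alpha(p-2)}$ is allowed since $p<p_*$. It replaces $\alpha$ by $\frac{3d-4}4+\frac{p-2}2\alpha$. Starting from $\alpha=\frac{d-1}2$, the iterates increase to $\frac{3d-4}{2(4-p)}$. This number tends to $\frac d2$ as $p\uparrow p_*$.
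\end{proof}

We next decompose in time frequency. We say that $e^{-i\sigma t}$ has frequency $\sigma$. For dyadic $k$, let $\Pi_k$ be a smooth projection to $|\sigma|\approx k^2$. By the norm of a multiplier $m(\sigma)$ we mean the $L^1$ norm of its kernel, which is $\les\|m\|_2^{1/2}\|m'\|_2^{1/2}$. For $r\le r'$ and $kr'\ge1$, the multiplier $\Pi_kR_0^\pm(\sigma)(r,r')$ therefore has norm
\begin{equation}\label{mult}
\les k^{d-2}\la kr\ra^{-(d-1)/2}(kr')^{1-d/2}.
\end{equation}
For all $k,r>0$ and $r'\ge1$ its norm is
\begin{equation}\label{mult2}
\les(k^{1/2}+k^{-1})\,r'^{\,1-d/2}.
\end{equation}

\begin{lemma}\label{lem:rep}
On frequencies $\sigma\ne0$ we have $\widehat u=R_0^\pm(\sigma)\widehat F$ with both signs. On frequencies $\sigma=k^2>0$,
\begin{gather}
\int_0^\infty j(kr)\widehat F(k^2,r)r^{d-1}dr=0,\label{norad}\\
\widehat u(r)=ic_dk^{d-2}\int_r^\infty\big[j(kr)h_+(kr')-h_+(kr)j(kr')\big]\widehat F(r')r'^{d-1}dr'.\label{volt}
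\end{gather}
For $kr\ge1$, with norms taken in $t$,
\begin{equation}\label{basic}
\|\Pi_ku(r)\|_\infty\les\frac{k^{-1/2}}{r^{(d-1)/2}}\int_{r/2}^\infty\|\Pi_kF(r')\|_\infty r'^{d/2}dr'+(kr)^{-10}\sup_{[r/2,2r]}a .
\end{equation}
\end{lemma}

\begin{proof}
The identities are meant after applying a multiplier in $C_c^\infty(\R\setminus0)$. Insert $e^{-\epsilon|\tau|}$ in \eqref{duh}. The result is $(-\Delta-i\partial_t\pm i\epsilon)^{-1}F$. It converges weakly and boundedly to $u(t)$ as $\epsilon\to0$, because $u$ is nonradiative. Since $\int a^pr^{d-1}dr<\infty$, we can pass to the limit in the kernels. The difference of the two formulas gives \eqref{norad}. Subtracting a multiple of \eqref{norad} gives \eqref{volt}.

The kernel in \eqref{volt} obeys \eqref{mult} when $kr\ge1$. This proves \eqref{basic} for positive frequencies. For negative ones, apply $R_0(\sigma)$ to the equation for $\chi u$, where $\chi$ is supported in $[r/2,2r]$ and equals one on $[2r/3,3r/2]$. With respect to $dr'$, the kernel and its $r'$ derivative have norms $O(k^{-1}e^{-ck|r-r'|})$ and $O(e^{-ck|r-r'|})$. The commutator gives the last term of \eqref{basic}, and $\chi F$ is controlled by the first.
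\end{proof}

For a bounded function of time let $[f]_s=\sup_kk^{2s}\|\Pi_kf\|_\infty$. For noninteger $s>0$ this is equivalent to the H\"older seminorm. The chain rule and interpolation give
\begin{equation}\label{tame}
[F(f)]_s\les\|f\|_\infty^{p-1}[f]_s,\qquad0<s<p,\quad s\notin\mathbb Z.
\end{equation}
Fix $s=p-\eps$, and define
\[ Y(r)=[u(\cdot,r)]_s,\qquad S(r)=\int_r^\infty a(r')^{p-1}Y(r')\,r'^{d/2}dr'. \]

\begin{lemma}\label{lem:reg}
For $r\ge\frac12$ we have $Y(r)\les r^{-d/2-2s+\eps}$ and $S(r)\les r^{-1-2p+\eps}$. On $r\ge1$, $u$ is Lipschitz in $(t,r)$.
\end{lemma}

\begin{proof}
Let $\beta=4-2\alpha(p-1)$, which is small and positive, and let $\rho(r)=\min(r^2,r^{1-\beta})$. We claim that
\[ \|\Pi_ku(r)\|_\infty\les\la r\ra^{-\alpha}(k\rho(r))^{-2s'},\qquad 0\le s'\le s . \]
This is clear if $s'=0$ or $k\rho\le1$. Suppose it holds for a value $s'$ which is zero or not an integer. Insert it in \eqref{tame} and \eqref{basic}. The integral converges because $\alpha p>\frac d2+1$. We gain the factor $k^{-1/2}r^{3/2-\alpha(p-1)}$ for $r\ge1$, and $k^{-1/2}r^{-1}$ for $r\le1$. Both equal $(k\rho)^{-1/2}$. Finitely many steps prove the claim, and hence the two bounds. Finally $\partial_tu$, and therefore $\Delta u$, is bounded on $r\ge\frac12$.
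\end{proof}

\section{Estimates Far from the Soliton}\label{sec:far}

We begin the proof of Theorem~\ref{thm:rigid}. Suppose that there is a sequence of counterexamples with $\delta\to0$. We omit its index and pass to subsequences freely. All constants are independent of the index.

Since $\la Q,\dot Q\ra\ne0$, the usual modulation argument \cite{W} gives
\[ u=e^{i\theta(t)}(Q_{\omega(t)}+h),\qquad\Re\la h,Q_\omega\ra=\Im\la h,\partial_\omega Q_\omega\ra=0, \]
with $|\omega'|+|\theta'-\omega|\les\int|h|e^{-r/2}dx$. By Lemma~\ref{lem:decay}, $\|h\|_{L^\infty_{t,x}}\to0$. Put $b=\frac{13}6-\frac d2$, and let $\eta$ be the least number such that
\[ |h(t,r)|\le\eta^\gamma Q_{\omega(t)}(r)^{1-\gamma}+\eta\la r\ra^b\qquad\text{for all }t,r. \]
Then $\eta\to0$, and $\eta>0$ because $u$ is not a standing wave. At some point $|h|$ exceeds half of the right side. After a time translation, a rotation, and a scaling by a factor near one, this point is $(0,r_0)$, with $\omega(0)=1$ and $\theta(0)=0$. The two inequalities persist up to constants.

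Define
\[ Q(R)=\eta,\qquad\mu=\eta^\gamma Q^{1-\gamma}+\eta\la r\ra^b,\qquad U=e^{-it}u-Q . \]
Thus $R\approx\log\frac1\eta$. For $|t|\le\eta^{-\gamma/4}$ the modulation equations give $|\omega-1|+|\theta-t|\les\eta^\gamma\la t\ra^2$. For larger times $\eta\la t\ra^{4/\gamma}\ge1$. Therefore
\begin{gather}
|U(t,r)|\les\la t\ra^{4/\gamma}\mu(r),\qquad|U(0,r_0)|\gtrsim\mu(r_0),\label{env}\\
|u(t,r)|\les Q(r)+\eta\la r\ra^b\qquad\text{if }|t|\le\eta^{-\gamma/4}\text{ or }r\ge2R.\label{env2}
\end{gather}
Let $L=\eta^{-6/13}$, so that $\eta L^b=L^{-d/2}$.

\begin{lemma}\label{lem:S}
For $r\ge R^{3/2}$ we have $S(r)\les\eta^p(r^{-1/4}+L^{-1/4})$. For $2R^{3/2}\le r\le2L^{0.96}$ we have $Y(r)\les\eta r^{b-2s}$.
\end{lemma}

\begin{proof}
Use \eqref{basic} and \eqref{tame} for $kr\ge1$, and \eqref{env2} for $kr\le1$. This gives
\begin{equation}\label{YS}
Y(r)\les r^{1-d/2}S(r/2)+\eta r^{b-2s},\qquad r\ge4R.
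\end{equation}
Since $\frac d2(p_*-1)=2$, there is $c>0$ with
\begin{equation}\label{small}
r^2(\eta r^b)^{p-1}\les\eta^c,\qquad r\le L^{0.99}.
\end{equation}
The number $\vartheta=2s-bp-\frac d2-1$ exceeds $\frac14$. Integrating \eqref{YS}, we obtain
\[ S(r)\les S(L^{0.99})+\eta^cS(r/2)+\eta^pr^{-\vartheta}. \]
After a bounded number of iterations, Lemma~\ref{lem:reg} gives
\[ S(r)\les L^{-0.99(1+2p)+\eps}+\eta^pr^{-\vartheta},\qquad r\ge R^{3/2}. \]
The first claim follows, since $0.99(1+2p)-\frac{13}6p>0.4$. Insert this bound in \eqref{YS} and divide by $\eta r^{b-2s}$. The term $\eta^pr^{-\vartheta}$ contributes the left side of \eqref{small}. For $r\le2L^{0.96}$, the other term contributes $L$ to the power $-0.03(1+2p)+0.04\cdot\frac{13}6+\eps$, which is negative.
\end{proof}

\begin{lemma}\label{lem:upper}
We have $r_0\le R^2$.
\end{lemma}

\begin{proof}
Suppose first that $R^2\le r_0\le L^{0.96}$. Consider $u(r_0^2t,r_0r)/(\eta r_0^b)$. By \eqref{env2} and \eqref{small}, these functions converge weakly to a solution $f$ of the free equation on $r>0$ with $|f|\les r^b$. By Lemma~\ref{lem:S} and the equation, the convergence is uniform near $(0,1)$. So $f\ne0$. Any part of $f$ with bounded time frequencies satisfies $(r^{d-1}f')'=r^{d-1}Bf$, where $B$ is a bounded operator on $L^\infty_t$. It also vanishes at $r=0$. Hence $r^{d-1}f'\to0$ there, and Gronwall's inequality gives $f=0$. This is a contradiction.

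Suppose next that $r_0\ge L^{0.96}$. By Lemma~\ref{lem:decay}, $r_0\les L^{1+\eps}$. We use the virial identity
\[ \frac{d^2}{dt^2}\int\phi|u|^2dx=\int\Big(4\phi''|u_r|^2-\Delta^2\phi\,|u|^2-\frac{2(p-1)}{p+1}\Delta\phi\,|u|^{p+1}\Big)dx . \]
Take $\phi(0)=0$ and $\phi'=\chi/r$, where $\chi$ is supported in $[R^2/2,2/\eta]$ and equals one on $J=[R^2,1/\eta]$. Then $|\phi|\les R$. On $J$ we have $\phi''=-r^{-2}$, $\Delta\phi\ge0$ and $\Delta^2\phi\ge0$. The region $r\approx1/\eta$ contributes $O(\eta^2)$. The region $r\approx R^2$ contributes $O(R^C\eta^2)$, since Lemma~\ref{lem:S} and the equation give $|u|+|u_r|\les R^C\eta$ there. Integrating against a bump function of $\eta t$ yields
\[ \int_{|t|\le1/\eta}\int_J|u_r|^2r^{d-3}dr\,dt\les R^C\eta . \]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{virial}
\int_{|t|\le1/\eta}|u(t,r_0)-u(t,R^2)|^2dt\les R^C\eta\,r_0^{4-d}.
\end{equation}
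Let $A=\eta r_0^b$. Then $|u(0,r_0)|\approx a(r_0)\approx A\gg a(R^2)$. By interpolation, $|u(t,r_0)|\gtrsim A$ for a time $c(A/Y(r_0))^{1/s}$. By Lemma~\ref{lem:reg} and $s>\frac{13}6$, this time is $\gtrsim r_0^3L^{-1-\eps}$, a quantity smaller than $1/\eta$. Now \eqref{virial} gives $r_0^{10/3}\les L^{19/6+\eps}$. So $r_0\les L^{0.95+\eps}$, again a contradiction.
\end{proof}

\section{Expansion Around the Soliton}\label{sec:exp}

We use the scales
\[ R_-=R-\log^2R,\qquad\Lambda=e^{\log^2R},\qquad T=e^{\sqrt R}. \]
Each of $\Lambda$, $T$, $1/\eta$ is larger than every power of the preceding member of the list $R,\Lambda,T,1/\eta$. A quantity is \emph{negligible} if it is $O(R^{-l})$ for every $l$, and we denote it by $O(R^{-\infty})$. By Lemma~\ref{lem:S},
\begin{equation}\label{SL}
S(\Lambda)=\eta^pO(R^{-\infty}).
\end{equation}

Let $\cN=F(Q+U)-F(Q)-V_1U-V_2\overline U$, $\vec U=(U,\overline U)$ and $\vec\cN=(\cN,-\overline\cN)$. By Lemma~\ref{lem:rep}, on time frequencies $\lambda\notin\{0,\pm1\}$,
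\begin{equation}\label{LS}
\vec U=\cR_0^+(\lambda)(\vec\cN-V\vec U).
\end{equation}
Fix an integer $K\ge4/\gamma$. Let $\cN_K(U)$ be the Taylor polynomial of $\cN$ of degree $K$ in $(U,\overline U)$. For $r\le R$, \eqref{env} gives
\begin{equation}\label{taylor}
|\cN-\cN_K(U)|\les Q^p|U/Q|^{K+1}\les(R\la t\ra)^C\eta^{p+1}/Q .
\end{equation}

\begin{lemma}\label{lem:spec}
There is a fixed finite set $\Omega$ in the group generated by $\Sigma$ with the following property. We can write $U=U_*+Z$, where the frequencies of $U_*$ lie within $C/T$ of $\Omega$, and
\[ \|(\la t\ra\la r\ra)^{-C}Z\|_{L^2_{t,x}}\les T^C\eta^p . \]
Moreover $|Z|\les(T\la t\ra\la r\ra)^C\eta^{p/2}$ for $r\ge1$, and $|Z|\les\la t\ra^C\eta^{1/7}$ for $r\le1$.
\end{lemma}

\begin{proof}
Let $\Omega_1=\Sigma$, and let $\Omega_{l+1}$ be the set of sums of $K$ elements of $\Omega_l$. Let $\chi$ be an even cutoff which equals one on $[-1,1]$ and is supported in $[-2,2]$. Put
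\[ m_l(\lambda)=\sum_{\nu\in\Omega_l}\chi\big((4K)^{-l}T(\lambda-\nu)\big),\qquad U_l=m_l(i\partial_t)U,\qquad Z_l=U-U_l . \]
Then $1-m_{l+1}$ annihilates $\cN_K(U_l)$. By \eqref{LS},
\[ \vec Z_{l+1}=(I-\cR_0^+M^{-1}V)\,\cR_0^+(1-m_{l+1})\vec\cN . \]
On the support of $1-m_{l+1}$, each derivative of $M^{-1}$ is $O(T^C)$ by Lemma~\ref{lem:res}. The same holds for $\cR_0^+:\la r\ra^{-C}L^2\to\la r\ra^CL^2$ by the limiting absorption principle \cite{Ag}. By Plancherel's theorem these multipliers act on polynomially weighted $L^2_t$ spaces with norm $O(T^C)$.

We split $\cN$ into three regions. On $r\ge\Lambda$ it equals $e^{-it}F(u)+O(e^{-r})$. By \eqref{mult2}, \eqref{tame} and \eqref{SL}, the image of this part under $\cR_0^+(1-m_{l+1})$ is $O(T^C\eta^p)$ in $L^\infty_{t,x}$. On $R\le r\le\Lambda$ we have $|\cN|\les(\Lambda\la t\ra)^C\eta^p$. On $r\le R$ we subtract $\cN_K(U_l)$, and use \eqref{taylor} together with
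\begin{equation}\label{diff}
|\cN_K(U)-\cN_K(U_l)|\les(T\la t\ra)^C\eta^\gamma Q^{p-1-\gamma}|Z_l| .
\end{equation}
Thus $\|Z_{l+1}\|\les T^C(\eta^p+\eta^\gamma\|Z_l\|)$, with polynomial weights that depend on $l$. Since $Z_1$ is bounded, $K$ steps give the $L^2$ estimate.

The kernels of the $m_l$ are bounded in $L^1$. So $Z$ has the regularity stated in Lemmas~\ref{lem:decay} and~\ref{lem:reg}, and the pointwise bounds follow by interpolation.
\end{proof}

\begin{lemma}\label{lem:lower}
We have $r_0\ge R-C\log R$.
\end{lemma}

\begin{proof}
Otherwise the ratio of the first term of $\mu(r_0)$ to the second tends to infinity. By Lemma~\ref{lem:spec}, $|Z|=o(1)\la t\ra^C\mu$ on $r\le 2R$. So $U$ differs by $o(\mu)$, locally in time, from its image under a fixed multiplier in $C_c^\infty$. That image is controlled by \eqref{env} and elliptic regularity. Hence $U/\mu(r_0)$, centered at $r_0$ if $r_0\to\infty$, converges locally uniformly to a function $U_\infty$ with $U_\infty(0)\ne0$. The limit is a sum of terms $e^{-i\nu t}$, $\nu\in\Omega$, times polynomials in $t$.

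If $r_0$ is bounded, then $i\partial_t\vec U_\infty=\cH\vec U_\infty$ and $|U_\infty|\les\la t\ra^CQ^{1-\gamma}$. The leading coefficient of each polynomial is an eigenfunction. By Lemma~\ref{lem:fast}, only $\nu=0$ occurs. So $\vec U_\infty(0)$ belongs to the generalized kernel, and the orthogonality conditions force it to vanish.

If $r_0\to\infty$, the leading coefficients satisfy $f''=(1-\nu)f$ and $|f(x)|\les e^{-(1-\gamma)x}$ on $\R$. They vanish, since $1-\nu\ne(1-\gamma)^2$.
\end{proof}

For $\omega>0$ let $K_\omega$ be a positive radial solution of $\Delta K_\omega=\omega K_\omega$ on $r>0$ which decays at infinity.

\begin{lemma}\label{lem:v}
There is a solution of the free equation of the form
\[ v(t,r)=v_0(r)+\sum_{\omega\in1-\Omega,\ \omega>0}c_\omega e^{i\omega t}K_\omega(r),\qquad\Delta v_0=0, \]
such that $|u-v|\les\eta T^{-1/2}$ for $|t|\le\Lambda^2$ and $R_-\le r\le\Lambda$. On $[R,R+1]$ each summand is $O(\eta R^C)$. For some $r_1=R+O(\log R)$,
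\begin{equation}\label{vinf}
\frac{v(t,r_1+x)}{Q(r_1)}\to v_\infty(t,x)=e^{it-x}+\sum_{0<\omega<1}a_\omega e^{i\omega t-\sqrt\omega x}+a_0+a_0'x
\end{equation}
locally uniformly in $\C^2$. The constants $a_\omega,a_0,a_0'$ are not all zero.
\end{lemma}

\begin{proof}
The summands of the last multiplier $m_l$ split $e^{it}(Q+U_*)$ into functions $u_\omega$, $\omega\in1-\Omega$. Each is a convolution of $u$ in time with a modulated Schwartz function of width $\approx T$. By \eqref{env2}, for $|t|\le\Lambda^2$ and $R_-\le r\le2\Lambda$,
\[ |u_\omega|\les\eta\Lambda^C,\qquad|(\partial_t-i\omega)u_\omega|+|(\Delta-\omega)u_\omega|\les\eta\Lambda^C/T . \]
We solve these differential equations. If $\omega>0$, the growing solution is exponentially small on $r\le\Lambda$, and $c_\omega e^{i\omega t}K_\omega$ remains. The case $\omega=0$ gives $v_0$. If $\omega<0$, then $|u_\omega|\les T^C\eta^p$ by \eqref{volt}, \eqref{env2} and \eqref{SL}. Together with the bound for $Z$, this proves the approximation.

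The frequencies are fixed and distinct. So a bound for the sum on a sufficiently long fixed time interval gives the same bound for each summand. On $[R,R+1]$ this gives $O(\eta R^C)$. At $r=R_-$, \eqref{env} gives $v-e^{it}Q=O(R^{-\infty})Q$. Hence for $r\ge R_-$ the summand with $\omega=1$ is $e^{it}Q(1+O(R^{-\infty}))$, and those with $\omega>1$ are $O(R^{-\infty})Q$.

Let $G=|v_0|+|v_0'|+\sum_{0<\omega<1}|c_\omega|K_\omega$. By \eqref{env} and Lemmas~\ref{lem:upper} and~\ref{lem:lower}, $G(r_0)\gtrsim\eta$. It follows that $R^{-C}\eta\les G(R)\les R^C\eta$. The summands of $G$ decay at strictly smaller exponential rates than $Q$. So $G(r_1)=Q(r_1)$ for some $r_1=R+O(\log R)$, and \eqref{vinf} follows.
\end{proof}

We now express the absence of radiation in terms of $v$. Fix a nonzero $\varphi\in C_c^\infty(1,2)$ with $\varphi\ge0$.

\begin{prop}\label{prop:test}
There is a function $\varsigma$, with $|\partial_k^l\varsigma(k)|\les_lk$ for large $k$, such that the following holds. Let $N\ge1$ be fixed, $\xi\approx R^N$, $|t_*|\les1$ and $R/2\le r_*\le2R$. Put
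\[ \Psi(t,r)=\int e^{ik^2(t-t_*)+ikr_*}\big[j(kr)+\varsigma(k)h_+(kr)\big]k^{\frac{d-1}2}\varphi(k/\xi)\,dk . \]
Then
\begin{equation}\label{I}
I(\xi):=\int_{R_-}^{R^2}\int_\R F(v)\Psi\,dt\,r^{d-1}dr=\eta^pO(R^{-\infty}).
\end{equation}
\end{prop}

\begin{proof}
At large frequencies $\lambda=1+k^2$, \eqref{LS} gives
\[ \vec\cN-V\vec U=\vec\cN-M^{-1}V\cR_0^+\vec\cN. \]
The first component of the left side is $e^{-it}F(u)$ at these frequencies. So \eqref{norad} says that the transform of $\vec\cN$ is annihilated by
\[ \vec e(k)=(j(kr),0)-\cR_0^+\vec q,\qquad\vec q=V^T(M^{-1})^T(j(kr),0). \]
By Lemma~\ref{lem:res}, $\vec q$ is bounded and analytic in $e^{-r/2}L^2$ for $|\Im k|<\frac14$. By \eqref{green}, for $r\ge1$,
\[ \vec e=(j+\varsigma h_+,0)+O(k^Ce^{-r/4}),\qquad\varsigma=-ic_dk^{d-2}\int jq_1r^{d-1}dr, \]
and this may be differentiated in $k$. Define $\vec\Psi$ like $\Psi$, with $e^{it}\vec e$ in place of the bracket. Then $\iint\vec\cN\cdot\vec\Psi=0$.

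The function $\vec\Psi$ annihilates all functions with time frequencies $O(1)$. By integration by parts it decays rapidly for $|t|\gg r+R$. The region $r\ge\Lambda$ contributes $O(\xi^CS(\Lambda))$, up to an exponentially small term, as in \eqref{mult2}. On $r\le R_-$ we subtract $\cN_K(U_*)$. We then use \eqref{taylor}, in which $\eta/Q$ is negligible, and \eqref{diff} with Lemma~\ref{lem:spec}.

On $R_-\le r\le\Lambda$ the terms $F(Q)$ and $V\vec U_*$ are annihilated, and $V\vec Z$ contributes $O(T^C\eta^{2p-1})$. The error in the formula for $\vec e$ is exponentially small in $R$. By Lemma~\ref{lem:v} we may replace $F(u)$ by $F(v)$. Finally, on $r\ge R^2$ the function $F(v)$ differs by $O(e^{-cR^2})$ from $F(v_0)$, which is annihilated. All these errors are $\eta^pO(R^{-\infty})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

We show that \eqref{I} fails when $(t_*,r_*)$ is a suitable zero of $v$. By a diagonal argument, each member of a countable family of quantities may be assumed to be either negligible or at least $R^{-C}$ in modulus, with its own $C$.

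\begin{lemma}\label{lem:zeros}
There is a rectangle in $\R^2$ on whose boundary $v_\infty$ does not vanish and has nonzero winding number. On this rectangle
\begin{equation}\label{loj}
|v(t,r_1+x)|\gtrsim Q(r_1)\prod_{l\le C}|t-t_l|
\end{equation}
for some bounded $t_l\in\C$, which depend on the index.
\end{lemma}

\begin{proof}
Let $v_\infty^*(t,x)=\overline{v_\infty(\bar t,\bar x)}$. We claim that the common zeros of $v_\infty$ and $v_\infty^*$ in $\C^2$ are isolated.

Consider common zeros with $\Im t\to+\infty$. If $\Re x\to+\infty$, the term of lowest frequency dominates $v_\infty$, which is impossible. If $\Re x\le C$, then $e^{-it-x}$ dominates the other exponentials in $v_\infty^*$. So $|a_0'x|\gtrsim e^{\Im t-\Re x}$, and then $a_0'x$ dominates $v_\infty$. By symmetry, $\Im t$ is bounded on the common zero set. It follows in the same way that $-\log(C\la x\ra)\le\Re x\le C$ there. Thus $e^{x^2-t^2}$ tends to zero at infinity on this set. By the maximum principle the set contains no curve, which proves the claim.

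Let $X$ be large. The argument of $v_\infty(t,-X)$ is $t+O(1)$, and that of $v_\infty(t,X)$ is $\omega t+O(1)$ for some $\omega<1$. On a segment $t=\text{const}$ without zeros the argument changes by $O(1)$. Indeed $\Re v_\infty(t,\cdot)$ vanishes identically or has boundedly many zeros, by Rolle's theorem. A long rectangle therefore has nonzero winding number.

Near each real zero of $v_\infty$, apply the Weierstrass preparation theorem in $x$ to the left side of \eqref{vinf} and to its conjugate. At real points the resultant of the two polynomials is $\les|v|/Q(r_1)$. It converges to an analytic function of $t$, which is not identically zero by the claim. This gives \eqref{loj}.
\end{proof}

By \eqref{loj} and the preparation theorem, $v$ has boundedly many zeros in the rectangle. Group together those at negligible distance from each other. Some group has nonzero total index. Let $(t_*,r_*)$ be a zero in this group, and translate time so that $t_*=0$.

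Suppose that at some $r$ one summand of $v$ is at least twice the sum of the moduli of the others. Then $F(v(\cdot,r))$ extends to a fixed strip $|\Im t|<c$, where it is $O(\eta^p\Lambda^C)$. Its integral against $\Psi$ is $O(e^{-c\xi^2})$.

The remaining $r\in[R_-,R^2]$ lie in boundedly many intervals of bounded length, which we call \emph{layers}. Indeed, the logarithmic derivative of $K_\omega$ is $-\sqrt\omega+o(1)$, and that of $v_0$ is small outside one interval of bounded length. The layers lie in $r\ge R-C\log R$. On each of them $v/A$ converges, as in \eqref{vinf}, to a nonzero exponential sum, for some $A\les\eta R^C$. So $v(0,\cdot)$ has boundedly many complex roots near the layer.

The roots with negligible imaginary part form groups at negligible distance from real points $\rho_l$, which are $R^{-C}$ apart. We may take $r_*$ to be one of these points. Outside intervals of radius $R^{-C_1}$ around them we have
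\begin{equation}\label{away}
|v|\ge R^{-C_2}A\qquad\text{for }|t|\le R^{-C_2},
\end{equation}
where $C_2$ depends on $C_1$. In the next lemma $x=r-\rho_l$, and the monomial $t^ax^{a'}$ has degree $2a+a'$.

\begin{lemma}\label{lem:form}
On a box $|t|+|x|\le R^{-C}$ we have $v=\tilde v+A\,O(R^{-\infty})$, where
\[ \tilde v=Ag\qquad\text{or}\qquad\tilde v=A\,(x-X(t)-iy(t))\,g . \]
The functions $g,X,y$ are holomorphic and $O(R^C)$ on a complex box of that size, and have the following properties.
\begin{itemize}
\item[(i)] $g=g_0H+(\text{terms of higher degree})$, with $|g_0|\ge R^{-C}$. Here $H$ is a fixed homogeneous polynomial of degree $2n\ge0$. It is even in $x$ and has no real zero outside the origin.
\item[(ii)] $X$ and $y$ are real for real $t$ and vanish at $0$. Either $y\equiv0$, or $y=t^q(y_0+O(R^Ct))$ with a fixed $q\ge1$ and $|y_0|\ge R^{-C}$.
\end{itemize}
At $r_*$ the second form occurs, and $y\not\equiv0$.
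\end{lemma}

\begin{proof}
Let $m$ be the number of roots in the group. The $x$ derivatives of $v/A$ at the origin are negligible up to order $m-1$, and the one of order $m$ is not. Use the free equation to compute the other Taylor coefficients. After a negligible change, $v/A$ is $g_0H_m$ plus terms of higher degree, where $H_m=e^{it\partial_x^2}x^m$. The roots of $H_m$ are $x=z\sqrt{-2it}$, where $z$ runs over the roots of a Hermite polynomial. These $z$ are real and simple. For even $m$ none of them is zero, and we have the first form.

Let $m$ be odd. After a parabolic rescaling by a power of $R$, our function is a small analytic perturbation of a multiple of $H_m$. Substitute $t=\zeta^2$, $x=\zeta z$ and divide by $\zeta^m$. The simple root $z=0$ continues to an analytic root $z(\zeta)$, which is odd by uniqueness. So $\zeta z(\zeta)=X(t)+iy(t)$ is analytic in $t$. Division by $x-X-iy$ gives $g$, with $H=H_m/x$. If all Taylor coefficients of $y$ are negligible, then $y$ is negligible on a smaller box, and we drop it. Otherwise we drop the coefficients before the first one that is not negligible.

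At $r_*$ the first form would give index zero, because $H$ is even in $x$. The second form with $y\equiv0$ would contradict \eqref{loj}.
\end{proof}

The singularity of $F$ enters through the following expansion.

\begin{lemma}\label{lem:moment}
Let $E\ge5$ be an integer, $\Theta$ a Schwartz function on $\R$, and $0<|y|\le1$. Then
\begin{align*}
\int F(z-iy)\Theta(z)dz&=\sum_{l<E}y^l\la f_l,\Theta\ra+|y|^py\sum_{l<E-4}C_l\,y^l\Theta^{(l)}(0)\\
&\quad+O(|y|^{E-1}\|\Theta\|_{C^E}).
\end{align*}
Here $f_l$ is the $l$th distributional derivative of a homogeneous function of degree $p$. The constants $C_l$ depend at most on $\sgn y$, and
\[ C_0=-i\sqrt\pi\,\Gamma(-\tfrac p2)/\Gamma(\tfrac{1-p}2)\ne0. \]
\end{lemma}

\begin{proof}
Let $y>0$; the other case follows by conjugation. Expand $F(z-i)$ at infinity in homogeneous terms $f_l$ of degree $p-l$. These extend to homogeneous distributions on $\R$, since $p\notin\mathbb Z$. The remainder $\varrho=F(z-i)-\sum_{l<E}f_l$ is a distribution of order at most $E$, and it is $O(|z|^{p-E})$ at infinity. It contributes $y^{p+1}\la\varrho,\Theta(y\,\cdot)\ra$. Now apply Taylor's formula to $\Theta$. The number $C_0=\la\varrho,1\ra$ is the analytic continuation in $p$ of $-i\int(1+z^2)^{(p-1)/2}dz$.
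\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We take $N$ large. The exponents $C$ below do not depend on $N$. We have already reduced $I(\xi)$ to the layers. On them we use a partition of unity in $r$ at scale $R^{-C}$, and we replace $v$ by $\tilde v$ near the points $\rho_l$. This is permitted because $\Psi=O(R^{-\infty}\la t\ra^{-2})$ for $|t|\ge R^3/\xi$, by integration by parts in $k$.

Consider the times $\xi^{-3/2}\les|t|\les R^3/\xi$, with smooth cutoffs. Near a point of the second form let $D=\partial_t+X'(t)\partial_r$. Elsewhere let $D=\partial_t$. By Lemma~\ref{lem:form} and \eqref{away}, each application of $D$ to $\tilde v$ or $v$ costs a factor $R^C/|t|$ relative to its modulus. The same then holds for $F(\tilde v)$ and $F(v)$. The phases $k^2t\pm kr$ have $D$-derivative $\approx\xi^2$. So each integration by parts gains $R^C\xi^{-1/2}$, and these times contribute $\eta^pO(R^{-\infty})$.

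For $|t|\les\xi^{-3/2}$, the terms of $\Psi$ which contain $h_+$ are negligible, since their phases have $k$-derivative $\gtrsim R$. The term
\[ \Psi_0=\frac12\int e^{ik^2t+ikr_*}h_-(kr)k^{\frac{d-1}2}\varphi(k/\xi)\,dk \]
remains. It decays rapidly outside $|t|\les\xi^{-2}$, $|r-r_*|\les\xi^{-1}$. Put
\[ t=\xi^{-2}\tau,\qquad r=r_*+X(t)+\xi^{-1}z,\qquad y_\xi(\tau)=\xi y(\xi^{-2}\tau). \]
Since $F$ is multiplicative,
\[ I(\xi)=\xi^{-2-(2n+1)p}\iint F(z-iy_\xi(\tau))\,\Theta(\tau,z)\,dz\,d\tau+\eta^pO(R^{-\infty}). \]
Here $\Theta$ is $\xi^{2np-1}A^pF(g)\Psi_0r^{d-1}$, cut off smoothly to $|\tau|,|z|\les\xi^{1/2}$. At $r_*$ we have $A\approx Q(r_1)\gtrsim\eta R^{-C}$.

We expand $g$ and $X$ in Taylor series and $h_-$ as a symbol. Since $|H|\approx(x^2+|t|)^n$, we obtain an expansion $\Theta\sim\sum_l\xi^{-l}\Theta_l$ to any fixed order, with
\[ |\partial_z^m\Theta_l|\les_B\eta^pR^C|\tau|^{-m/2}(1+|\tau|+|z|)^{-B}\qquad\text{for all }B. \]
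The remainders obey the corresponding bounds. The leading term satisfies
\[ \Theta_0(\tau,0)=c_*|\tau|^{np}(\sgn\tau)^n\int e^{ik^2\tau}\varphi(k)\,dk,\qquad|c_*|\gtrsim\eta^pR^{-C}. \]
Also $y_\xi=\xi^{1-2q}\tau^q(y_0+\cdots)$, where the dots stand for a power series in $\tau/\xi^2$, and $|y_\xi|\le1$ on the support of $\Theta$.

Apply Lemma~\ref{lem:moment} and integrate in $\tau$. The powers of $y_\xi$ compensate the factors $|\tau|^{-m/2}$. Put $\kappa=(2q-1)(p+1)$ and fix an integer $E>\kappa$. We get
\begin{equation}\label{final}
\eta^{-p}\xi^{2+(2n+1)p}I(\xi)=\sum_{l<E}\alpha_l\xi^{-l}+\sum_{l<E}\beta_l\xi^{-\kappa-l}+O(R^C\xi^{-E}),
\end{equation}
where $\alpha_l$ and $\beta_l$ do not depend on $\xi$. With $\nu=np+q(p+1)$,
\[ \beta_0=\eta^{-p}c_*C_0|y_0|^py_0\int|\tau|^\nu(\sgn\tau)^{n+q}\int e^{ik^2\tau}\varphi(k)\,dk\,d\tau . \]
The number $\nu$ is irrational. So the Fourier transform of $|\tau|^\nu(\sgn\tau)^{n+q}$ is a nonzero multiple of $\sigma^{-\nu-1}$ on $\sigma>0$. Since $\varphi\ge0$, it follows that $|\beta_0|\gtrsim R^{-C}$.

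The number $\kappa$ is irrational as well, so the exponents in \eqref{final} are distinct. By Proposition~\ref{prop:test}, the left side is negligible at $\xi=2^mR^N$, $0\le m<2E$. Inverting a fixed Vandermonde matrix gives $|\beta_0|\les R^{C-N(E-\kappa)}$. For large $N$ this is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By orbital stability, Lemma~\ref{lem:limit} and Theorem~\ref{thm:rigid}, every weak limit point of $u(t)$ as $t\to\infty$ has the form $e^{i\theta}Q_\omega$. To show that $\omega$ is unique we must control the energy of the radiation.

\begin{lemma}\label{lem:ext}
There is $\kappa>0$ such that $\int_J\|u\|^{p-1}_{L^\infty(r\ge2\rho)}dt\les\rho^{-\kappa}$ for every $\rho\ge1$ and every interval $J$ of length $\rho$.
\end{lemma}

\begin{proof}
Let $w=\chi(r/\rho)r^{(d-1)/2}u$, where $0\le\chi\le1$, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Then
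\[ (i\partial_t+\partial_r^2)w=-\chi r^{(d-1)/2}F(u)+O_{L^2(\R)}(\rho^{-1}). \]
Apply the Strichartz estimate on the line, with the first term in $L^{4/3}_tL^1_r$. Since $\chi\le\chi^{p-2}$,
\[ \|w\|_{L^4(J;L^\infty)}\les1+\rho^{-\kappa}\|w\|_{L^4(J;L^\infty)}^{p-2},\qquad\kappa=\frac{(d-1)(p-1)}2-\frac{5-p}4>0. \]
So this norm is bounded. H\"older's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $w(t)=u(t)-e^{it\Delta}u_+$. If $t_n\to\infty$ and $w(t_n)\rightharpoonup w_\infty$, then $\nabla w(t_n)\to\nabla w_\infty$ in $L^2$.
\end{lemma}

\begin{proof}
It suffices to show that $\la\nabla w(t_n),\phi_n\ra\to0$ whenever $\phi_n\rightharpoonup0$ in $L^2$. Frequencies below $\nu$ contribute $O(\nu)$, so we fix $\nu>0$ and discard them.

Partition $\R^d$ into finitely many narrow cones $\Gamma$. For each cone choose symbols $m^\pm$, smooth on the sphere and homogeneous of degree zero, with $m^++m^-=1$ and
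\[ |x+2\tau\zeta|\gtrsim|x|+|\tau||\zeta|\qquad\text{for }x\in\Gamma,\ \zeta\in\operatorname{supp}m^\pm,\ \pm\tau\ge0. \]
Let $\phi_n^\pm=m^\pm(-i\nabla)P_{>\nu}1_\Gamma\phi_n$. By nonstationary phase,
\begin{equation}\label{enss}
|e^{i\tau\Delta}\phi_n^\pm(x)|\les_\nu|\tau|^{-10},\qquad\pm\tau\ge1,\quad|x|\le c\nu|\tau|.
\end{equation}
For $\phi_n^+$ we use the Duhamel formula for $w(t_n)$ from $+\infty$. For $\phi_n^-$ we use the one from time zero, whose linear term tends to zero by \eqref{enss}. In both cases we are left with an integral of $\la\nabla F(t_n+\tau),e^{i\tau\Delta}\phi_n^\pm\ra$ over a subinterval of $\pm\tau\ge0$.

By \eqref{enss} and Lemma~\ref{lem:ext}, the part $|\tau|\ge\tau_0$ tends to zero as $\tau_0\to\infty$, uniformly in $n$. For $|\tau|\le\tau_0$, the region $|x|\ge\rho$ contributes uniformly little for large $\rho$, by \eqref{strauss}. On the remaining bounded set $\nabla F$ is bounded in $L^\infty_tL^{4/3}_x$. There $e^{i\tau\Delta}\phi_n^\pm\to0$ in $L^2_{t,x}$ by local smoothing, and hence in $L^1_tL^4_x$ by interpolation with a Strichartz estimate.
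\end{proof}

Let $E(u)=\frac12\|\nabla u\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}$. Suppose that $u(t_n)\rightharpoonup e^{i\theta}Q_\omega$. Lemma~\ref{lem:compact} and the conservation of energy give
\[ E(u(0))-\tfrac12\|\nabla u_+\|_2^2=E(Q_\omega)=\omega^{1+\frac2{p-1}-\frac d2}E(Q). \]
Since $E(Q)<0$, this determines $\omega=\omega_+$. Choose $\theta(t)$ to minimize $\|\nabla(w(t)-e^{i\theta}Q_{\omega_+})\|_2$. By Lemma~\ref{lem:compact} the minimum tends to zero. The convergence in $L^q$ follows from the Gagliardo--Nirenberg inequality and the decay of $e^{it\Delta}u_+$. \qed

\end{document}
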